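\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\D{\mathbb D}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\YY{\mathcal Y}
\def\EE{\mathcal E}
\def\MM{\mathcal M}
\def\WW{\mathcal W}
\def\AAA{\mathcal A}
\def\BB{\mathcal B}
\def\hV{\widehat V}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Fano orbifolds and minimal log discrepancies]{Rational curves on Fano orbifolds\\ and minimal log discrepancies}
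\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the contracting $\C^*$-action on an affine cone to construct rational curves that avoid singularities. We prove that the smooth locus of every complex klt Fano variety is rationally connected, and we prove the corresponding statement for Fano orbifolds. It follows that every klt singularity of dimension at least two receives a map from a smooth surface germ which meets the singular locus only at the origin. From this we deduce Shokurov's conjectured bound: the minimal log discrepancy at a point never exceeds the dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
We construct rational curves that stay away from the singularities of a Fano variety, and we use them to bound minimal log discrepancies. The two subjects meet in affine cones with a contracting $\C^*$-action: the anticanonical cone over a klt Fano variety is a klt singularity, and every klt singularity has an exceptional divisor which is a Fano orbifold. All varieties are complex.

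Consider the smooth case first. Mori's bend-and-break \cite{Mor79} shows that a Fano manifold is covered by rational curves, and by \cite{Cam92,KMM92} any two of its points are joined by one. Rational connectedness persists for klt Fano varieties \cite{Zha06,HM07}. However, the curves so obtained may run through singular points, where their deformations are hard to control.

Miyanishi conjectured that the smooth locus of a log del Pezzo surface is covered by complete rational curves. Keel--McKernan \cite{KM99} proved this, together with rational connectedness, by a long classification. The statement in higher dimensions has remained a conjecture, as has Campana's version for orbifolds \cite{Cam11}. The strongest general result known to us is due to Jovanovic--Lehmann--Riedl \cite{JLR25}: the smooth locus contains free curves of some genus. Their theorem is an essential input below.

On the local side, Shokurov \cite{Sho88} conjectured that the minimal log discrepancy at a point of an $n$-dimensional variety is at most $n$. This is known for $n\leq 3$ and for toric varieties (see \cite{Amb99}), and for local complete intersections \cite{EMY03,EM04}. To our knowledge, no bound depending only on $n$ was known for any $n\geq 4$. The work closest to ours is that of Li--Zhou \cite{LZ25}. Following McLean's description of discrepancies by Reeb orbits \cite{McL16}, they proved the bound by a dimension count for orbifold rational curves, assuming that the singularity is both isolated and a Fano cone. We remove both assumptions.

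\subsection{Fano orbifolds}
An {\bf orbifold pair} $(V,\Delta)$ consists of a normal variety $V$ and a divisor
\[
\Delta=\sum (1-\tfrac{1}{m_i})D_i,
\]
where the $D_i$ are distinct prime divisors and the $m_i$ are positive integers. It is a {\bf Fano orbifold} if $V$ is projective of positive dimension, $(V,\Delta)$ is klt, and $-(K_V+\Delta)$ is ample. We call a closed subset {\bf small} if it has codimension at least two.

\begin{thm}\label{T:RC}
Let $(V,\Delta)$ be a Fano orbifold, and let $\Sigma\subset V$ be a small subset containing $\Sing V$. Then two general points of $V$ lie on a rational curve $f:\P^1\to V\setminus\Sigma$ such that $f^*D_i$ is divisible by $m_i$ for all $i$.
\end{thm}

\begin{cor}
The smooth locus of a klt Fano variety is rationally connected.
\end{cor}

\subsection{Minimal log discrepancies}
Let $X$ be normal, and let $\Delta\geq 0$ be an $\R$-divisor with $K_X+\Delta$ $\R$-Cartier. For a prime divisor $E$ on a birational model $\pi:Y\to X$, the {\bf log discrepancy} is
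\[
a(E;X,\Delta)=1+\mathrm{coeff}_E\big(K_Y-\pi^*(K_X+\Delta)\big).
\]
The {\bf minimal log discrepancy} $\mld_x(X,\Delta)$ is the infimum of these numbers over all $E$ with centre $x$. Theorem \ref{T:RC} has the following local consequence.

\begin{thm}\label{T:germ}
Let $X$ be a klt variety, and let $\Sigma\subset X$ be a small subset containing a closed point $x$. Then there is a holomorphic germ $F:(\C^2,0)\to (X,x)$ with $F^{-1}(\Sigma)=\{0\}$.
\end{thm}

A dimension count for holomorphic discs then gives Shokurov's bound.

\begin{thm}\label{T:mld}
For every log canonical pair $(X,\Delta)$ and every closed point $x\in X$,
\[
\mld_x(X,\Delta)\leq \dim X.
\]
\end{thm}

\begin{rmk}
Shokurov also predicted that $\mld_x(X,\Delta)>\dim X-1$ forces $x$ to be a smooth point. We do not prove that part of his conjecture.
\end{rmk}

\subsection{An overview of the method}
Our formulation in terms of cones draws on Ritter--\v{Z}ivanovi\'c \cite{RZ25}. They study a space through an equivariant map $\Upsilon$ to a vector space, whose components are homogeneous functions on an affine cone. Holomorphic curves are controlled one component at a time. A sufficiently high power of a contracting action dominates the growth of every component, and twisting by such an action produces their rotation classes. We use similar coordinates and a similar twist on the singular cone $\hV$ over $V$, without Floer theory.

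Take a family $u_\beta:C\to V$ of free curves which sends $z_0\in C$ to a fixed general point and degenerates as $\beta\to 0$. A high power of the contracting action clears the poles of the components, and gives a holomorphic map $\Phi(\beta,z)$ to $\hV$. Classical bend-and-break would now examine the limit $\beta=0$, which is where singularities are picked up.

We instead fix $z$ near $z_0$ and regard $\beta$ as the coordinate on the curve. At $z=z_0$ this disc is an orbit $\beta\mapsto\beta^k\cdot y$ of the action. For $z\neq z_0$ it is a perturbed orbit, and it can meet the singular locus only at $\beta=0$. By varying $y$, we close it up to a section of the bundle over $\P^1$ clutched by the $k$-th power of the rotation. The result is a rational curve with \emph{one} bad point (Section \ref{S:cone}).

Since there is only one bad point, a cyclic cover makes all contact orders there as divisible as we wish. We then remove the contacts along the steps of a minimal model program, by induction on dimension (Section \ref{S:remove}). Section \ref{S:mld} contains the local results.

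\section{Free curves on orbifolds}\label{S:free}

\subsection{Notation and conventions}
An {\bf orbifold} is a smooth connected separated Deligne--Mumford stack of finite type, with quasi-projective coarse space. The domains of our maps are always ordinary curves, without stacky points.

Let $(V,\Delta)$ be an orbifold pair, and let $\Sigma$ be a small subset containing the singular loci of $V$ and of $\Supp\Delta$. We write $\VV$ for the root stack over $V\setminus\Sigma$ with order $m_i$ along $D_i$. A map $f$ from a smooth curve to $V\setminus\Sigma$, with image not contained in $\Supp\Delta$, lifts to $\VV$ precisely when $m_i$ divides $f^*D_i$ for all $i$. Conversely, an orbifold with trivial generic stabiliser agrees, away from a small subset, with the root stack of its branch divisor.

A map $f:C\to\YY$ from a smooth projective curve to an orbifold is {\bf free} if $H^1(C,f^*T_\YY(-p))=0$ for all $p\in C$. For $C=\P^1$ this says that $f^*T_\YY$ is nef.

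\begin{lm}\label{L:standard}
Let $\YY$ be an orbifold.
\begin{enumerate}
\item Near a free map, the evaluation map $C\times\mathrm{Hom}(C,\YY)\to\YY$ is smooth. A general deformation of a free map avoids any given small subset.
\item A rational curve through a very general point of $\YY$ is free.
\item Let $f$ be a map from a nodal curve of genus zero with $H^1(f^*T_\YY)=0$. Then its deformation space is smooth, and the general deformation has smooth domain. If $f$ is the union of two free rational curves, then the general deformation is free.
\end{enumerate}
\end{lm}

These facts are in \cite[II.3 and II.7]{Kol96}. The proofs use only infinitesimal deformation theory and generic smoothness, so they apply to the Hom-stacks of \cite{Ols06}. By (1), we may enlarge $\Sigma$ whenever we look for free curves in $\VV$.

\subsection{A criterion for rational connectedness}

\begin{de}
A rational function $q$ {\bf varies along} a curve $f$ if there is a smooth point $s$ of the domain such that $q$ is regular at $f(s)$ and $(q\circ f)'(s)\neq0$.
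\end{de}

This condition is preserved by small deformations, including those that smooth a node.

\begin{lm}\label{L:criterion}
Let $(V,\Delta)$ be an orbifold pair with $V$ projective. Suppose that every non-constant rational function on $V$ varies along some free rational curve in $\VV$. Then two general points of $V$ are joined by a rational curve in $\VV$.
\end{lm}

\begin{proof}
By a free family we mean an irreducible component of the space of free rational curves. For a free family $\MM$, let $\Gamma_\MM\subset V\times V$ be the closure of the set of pairs $(f(\infty),f(0))$ with $f\in\MM$. Choose $\MM$ so that $\Gamma:=\Gamma_\MM$ has maximal dimension.

Let $\MM'$ be any free family, and let $\mathcal N$ be a component of the space of pairs $(f,f')\in\MM\times\MM'$ glued at $f(0)=f'(\infty)$. By Lemma \ref{L:standard}(3), the points $(f(\infty),f'(s))$, for $(f,f')\in\mathcal N$ and $s\in\P^1$, all lie in $\Gamma_{\MM''}$ for one free family $\MM''$. They form an irreducible set. Its closure contains $\Gamma$, as one sees by taking $s=\infty$, because $\mathcal N\to\MM$ is smooth. By maximality, all these points lie in $\Gamma$.

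Write $\Gamma^y$ for the fibre of the second projection of $\Gamma$ over $y$. We have shown that $\Gamma^{f'(\infty)}\subset\Gamma^{f'(s)}$ for general $f'\in\MM'$. Since $\MM'$ is invariant under reparametrisation, equality holds for general $s$. So the rational map $y\mapsto\Gamma^y$, from $V$ to a Chow variety, is constant along the general member of every free family. By hypothesis it is constant. As $\Gamma$ dominates both factors, $\Gamma=V\times V$.
\end{proof}

\section{Contracting actions and curves with one bad point}\label{S:cone}

Throughout this section $(V,\Delta)$ is a Fano orbifold of dimension $n$, and $q$ is a non-constant rational function on $V$.

\subsection{The cone and its homogeneous coordinates}
Put $L=-(K_V+\Delta)$. The coefficient of $D_i$ in $L$ has denominator exactly $m_i$. Define
\[
\hV=\mathrm{Spec}\bigoplus_{j\geq0}H^0(V,\lfloor jL\rfloor).
\]
This is a normal affine variety of dimension $n+1$ with an effective contracting $\C^*$-action. Homogeneous generators of weights $w_j>0$ give an equivariant closed embedding
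\[
\Upsilon=(\Upsilon_1,\ldots,\Upsilon_e):\hV\hookrightarrow\C^e.
\]

We use the standard dictionary between cones and pairs \cite{Wat81,Kol04}. The quotient of a punctured normal cone is an orbifold pair, whose multiplicities are the orders of the stabilisers in codimension one. The cone is klt precisely when this pair is a Fano orbifold whose anti-log-canonical class is a positive rational multiple of the polarisation. In particular $\hV$ is klt.

Let $\hV^\circ$ be the preimage of $V\setminus\Sigma$ in $\hV\setminus\{0\}$. Then $\VV=[\hV^\circ/\C^*]$, and the tautological line bundle is $\det T_\VV$. Thus a map $u:C\to\VV$ consists of a line bundle $M\cong u^*\det T_\VV$ and sections $u_j\in H^0(C,M^{w_j})$, which take values in $\hV^\circ$ in every local trivialisation. We regard $q$ also as an invariant rational function on $\hV$.

\subsection{Free curves of higher genus}
For a vector bundle on a curve, $\mu_{\min}$ denotes the least slope of a non-zero quotient bundle.

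\begin{thm}[Jovanovic--Lehmann--Riedl \cite{JLR25}]\label{T:JLR}
Let $W$ be a klt Fano variety. There are a smooth projective curve $C$, of some genus $g$, and a morphism $v:C\to W\setminus\Sing W$ with $\mu_{\min}(v^*T_W)\geq 2g+1$.
\end{thm}

\begin{cor}\label{C:higher}
There are a smooth projective curve $C$, of some genus $g$, and a map $u:C\to\VV$ with $\mu_{\min}(u^*T_\VV)\geq2g+1$.
\end{cor}

\begin{proof}
Let $\C^*$ act on $\hV\times\C$, with weight one on the second factor. This is a klt cone, and its points with non-trivial stabiliser form a small subset. So its quotient $W$ is a klt Fano variety, with zero boundary.

Let $W^\circ\subset W$ be the image of the set of points of $\hV^\circ\times\C$ with trivial stabiliser. Its complement is small, and the first projection induces a smooth morphism $W^\circ\to\VV$. The curve $v$ of Theorem \ref{T:JLR} is free, and the slope condition is open. After a general deformation we may therefore assume that $v$ lands in $W^\circ$. Let $u$ be its projection to $\VV$. Then $u^*T_\VV$ is a quotient of $v^*T_W$.
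\end{proof}

\subsection{Perturbing the orbits of the action}

\begin{prop}\label{P:Phi}
There are a ball $U\subset\C^{n+1}$ centred at $0$, a biholomorphism $y$ from $U$ onto an open subset of $\hV^\circ$ on which $q$ is regular, integers $k,\nu\geq1$, and a holomorphic map
\[
\Phi:\{|\beta|<2\}\times U\times\{|z|<\varepsilon\}\to\hV,
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\Phi(\beta,\eta,0)=\beta^k\cdot y(\eta)$.
\item[(b)] $\Phi(\beta,\eta,z)\in\hV^\circ$ whenever $\beta\neq0$.
\item[(c)] For every $\eta\in U$, the function $\delta(\beta,\eta):=\partial_z(q\circ\Phi)|_{z=0}$, which is holomorphic for $\beta\neq0$, has a pole of order exactly $\nu$ at $\beta=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the curve of Corollary \ref{C:higher}, and let $m\geq 2g+1$ be the degree of $u^*T_\VV$. Fix a point $z_0\in C$ and a local coordinate $z$ centred there. The slope bound gives
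\begin{equation}\label{E:H1}
H^1(C,u^*T_\VV(-2z_0))=0.
\end{equation}
Choose a Poincar\'e bundle on $\Pic^m(C)\times C$, trivialised along $z_0$. The spaces $\bigoplus_jH^0(C,M^{w_j})$ form a vector bundle over $\Pic^m(C)$. Let $\mathcal Q$ be the locally closed subscheme of this bundle consisting of the tuples $(u_j)$ that define a map $u:C\to\VV$ satisfying \eqref{E:H1}. It is non-empty, and it parametrises such maps together with a lift of $u(z_0)$ to $\hV^\circ$.

By \eqref{E:H1}, the evaluation map $\mathrm{ev}:\mathcal Q\to\hV^\circ$ at $z_0$ is smooth, and its fibres have tangent spaces $H^0(u^*T_\VV(-z_0))$. Consider the rational function $\delta(u)=\partial_z(q\circ u)(z_0)$ on $\mathcal Q$. Its derivative along a section $\xi$ vanishing at $z_0$ is $dq(\xi'(z_0))$, and by \eqref{E:H1} the vector $\xi'(z_0)$ is arbitrary. So $\delta$ is non-constant on the geometric generic fibre of $\mathrm{ev}$.

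Choose a smooth curve mapping to that fibre on which $\delta$ is non-constant. On its smooth completion, choose a point where $\delta$ has a pole, of order $\nu$ say, and a local parameter $\beta$ at this point. Since $\Pic^m(C)$ is projective, the line bundle $M$ extends over $\beta=0$. Each component $u_j$ then has a pole of some finite order $\nu_j\geq0$. Fix an integer
\[
k\geq\max\{1,\ \nu_1/w_1,\ \ldots,\ \nu_e/w_e\}.
\]

All these data are defined over a variety which is \'etale over $\hV^\circ$. Restrict to a small ball $U$ around a general point of that variety. We get a chart $y$, and a holomorphic family $u_{\beta,\eta}\in\mathcal Q$ for $0<|\beta|<2r$ and $\eta\in U$, with $\mathrm{ev}(u_{\beta,\eta})=y(\eta)$. We may assume that the leading coefficient of $\delta$ in $\beta$ does not vanish on $U$.

After shrinking $r$ and $U$, trivialise the family of line bundles near $z_0$, extending the given trivialisation along $z_0$. Put
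\[
\Phi(\beta,\eta,z)=\beta^k\cdot u_{\beta,\eta}(z).
\]
Its $j$-th component is $\beta^{kw_j}u_j$, which is holomorphic across $\beta=0$ by the choice of $k$. Properties (a) and (b) are clear, and (c) holds because $q$ is invariant. Finally, replace $\beta$ by $r\beta$ and $y$ by $r^k\cdot y$.
\end{proof}

\subsection{Closing up the perturbed orbits}
Let $\WW$ be the Banach algebra of absolutely convergent Fourier series on the unit circle. Let $\WW_+$ be the subalgebra of series without negative modes, and let $\Pi_+:\WW\to\WW_+$ be the projection, which is bounded. Elements of $\WW_+$ extend holomorphically to the unit disc $\D$, with supremum at most their norm. Likewise, series without positive modes extend to $\P^1\setminus\D$.

\begin{prop}\label{P:close}
There is a non-empty subset of $V$, open in the Euclidean topology, each of whose points equals $f(\infty)$ for some morphism $f:\P^1\to V$ such that
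\begin{enumerate}
\item the restriction of $f$ to $\P^1\setminus\{0\}$ lifts to $\VV$;
\item $q$ varies along $f$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\beta$ near the unit circle and $(\eta,z)$ near $0$, property (a) allows us to define
\[
\Theta(\beta,\eta,z)=y^{-1}\big(\beta^{-k}\cdot\Phi(\beta,\eta,z)\big)\in\C^{n+1},
\qquad\text{so that}\quad\Theta(\beta,\eta,0)=\eta.
\]
We now let $\eta$ depend on $\beta$. Expanding $\Theta$ as a power series in $(\eta,z)$ shows that
\[
G:\WW_+^{n+1}\times\C\to\WW_+^{n+1},\qquad G(\eta,z)=\Pi_+\,\Theta(\beta,\eta(\beta),z),
\]
is defined and holomorphic near $0$. Moreover $G(\eta,0)=\eta$. By the implicit function theorem, for $a\in\C^{n+1}$ and $z\in\C$ near $0$ the equation $G(\eta,z)=a$ has a unique small solution $\eta_{a,z}$. It depends holomorphically on $(a,z)$, and $\eta_{a,0}=a$.

The function $\theta(\beta)=\Theta(\beta,\eta_{a,z}(\beta),z)$ is small and has no positive modes. So it extends holomorphically to $\P^1\setminus\D$, with values in $U$ and $\theta(\infty)=a$. Define
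\[
\widehat f(\beta)=
\begin{cases}
\Phi(\beta,\eta_{a,z}(\beta),z) & \text{for }|\beta|\leq1,\\
\beta^k\cdot y(\theta(\beta)) & \text{for }|\beta|\geq1.
\end{cases}
\]
The two formulas agree on the circle, so $\widehat f:\C\to\hV$ is holomorphic by Morera's theorem. Its $j$-th component grows at most like $|\beta|^{kw_j}$, and so is a polynomial. Hence $\widehat f$ induces a morphism $f:\P^1\to V$.

By (b), $\widehat f$ maps $\C^*$ into $\hV^\circ$. Near $\infty$, the map $f$ is induced by $y\circ\theta$, which also takes values in $\hV^\circ$. This proves (1). The point $f(\infty)$ is the image of $y(a)$, and these points fill an open set.

For (2), on the unit circle we have
\[
q\circ f=q\big(y(\eta_{a,z}(\beta))\big)+z\,\delta(\beta,a)+O(z^2).
\]
The first term has no negative modes. By (c), the Fourier coefficient of $\beta^{-\nu}$ in $q\circ f$ is therefore $c(a)z+O(z^2)$, with $c(a)\neq0$. So $q\circ f$ is non-constant for small $z\neq0$.
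\end{proof}

\section{Removing the bad point}\label{S:remove}

\subsection{Rational curves in exceptional divisors}

\begin{de}\label{D:plt}
A {\bf plt contraction} consists of an orbifold pair $(Y,B)$ and a projective birational morphism $\phi:Y\to Y'$ such that
\begin{itemize}
\item the exceptional locus of $\phi$ is a $\Q$-Cartier prime divisor $E\not\subset\Supp B$;
\item $(Y,E+B)$ is plt;
\item $-E$ and $-(K_Y+E+B)$ are $\phi$-ample.
\end{itemize}
\end{de}

We need the fact that klt orbifold pairs have quotient singularities in codimension two (see \cite{CGG24}, and \cite[Chapter 3]{Kol13} for the surface case). Precisely: outside a closed subset of codimension at least three, a klt orbifold pair $(Y,B)$ is the coarse space of an orbifold with trivial generic stabiliser and branch divisor $B$.

\begin{lm}\label{L:line}
Consider a plt contraction, and assume Theorem \ref{T:RC} in dimensions less than $\dim Y$. Then there are an integer $d\geq1$ and an orbifold $\YY$ with the following properties.
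\begin{enumerate}
\item The coarse space of $\YY$ is the complement in $Y$ of a closed subset of codimension at least three. The generic stabiliser is trivial, and the branch divisor is $B+(1-\frac1d)E$.
\item The reduced preimage $\EE\subset\YY$ of $E$ is smooth.
\item There is a rational curve $\ell:\P^1\to\EE$, free in $\EE$, with $\EE\cdot\ell=-1$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\YY_1$ be the orbifold associated with $(Y,B)$ as above, and let $\EE_1$ be the preimage of $E$. The pair $(\YY_1,\EE_1)$ is plt, so $\EE_1$ is normal. After deleting a further subset of codimension at least three, $\EE_1$ is smooth.

By adjunction, $K_{\EE_1}$ is the pull-back of $(K_Y+E+B)|_E=K_E+\Diff_E(B)$. So $\Diff_E(B)$ is the branch divisor of $\EE_1\to E$, and $(E,\Diff_E(B))$ is a klt orbifold pair. Let $E_0$ be a connected component of a very general fibre of $E\to\phi(E)$. With the restriction of $\Diff_E(B)$, it is a Fano orbifold of dimension less than $\dim Y$. The deleted subset meets $E_0$ in a small subset.

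Theorem \ref{T:RC} now gives a non-constant rational curve $\ell_1$ in $\EE_1$ which is contracted by $\phi$ and passes through a very general point. It is free in $\EE_1$ by Lemma \ref{L:standard}(2). Put $d=-\EE_1\cdot\ell_1$. This is an integer, and it is positive since $-E$ is $\phi$-ample.

Let $\YY$ be the $d$-th root stack of $\YY_1$ along $\EE_1$. The $d$-th root $\OO(-1)$ of $\ell_1^*\OO(\EE_1)=\OO(-d)$, with its zero section, defines a lift $\ell:\P^1\to\EE$ with $\EE\cdot\ell=-1$. The map $\EE\to\EE_1$ is \'etale, so $\ell$ is free.
\end{proof}

\subsection{Pushing a free curve off an exceptional divisor}

\begin{lm}\label{L:push}
In the situation of Lemma \ref{L:line}, suppose that a rational function $q$ varies along some free rational curve in $\YY$. Then $q$ varies along a free rational curve in $\YY\setminus\EE$.
\end{lm}

\begin{proof}
A general deformation of a free curve is not contained in $\EE$, so free curves have non-negative intersection with $\EE$. Among the free rational curves along which $q$ varies, choose $f$ with $\EE\cdot f$ minimal, and general in its family. It suffices to show that $\EE\cdot f=0$.

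Suppose not. The free deformations of $\ell$ cover a dense open subset of $\EE$, whose complement in $\EE$ is small in $\YY$. So $f$ avoids that complement, and we may assume that $\ell$ passes through a point $f(p)\in\EE$. Let $h$ be the nodal curve obtained by gluing $f$ and $\ell$ there. We have an exact sequence
\[
0\to f^*T_\YY(-p)\to h^*T_\YY\to\ell^*T_\YY\to0.
\]
The first term has no $H^1$, because $f$ is free. The last term is an extension of $\OO(-1)$ by the nef bundle $\ell^*T_\EE$, so it has no $H^1$ either. By Lemma \ref{L:standard}(3), the deformation space of $h$ is smooth, and its general member is an irreducible rational curve $f'$.

Every small deformation of $f$ meets $\EE$ near $f(p)$. Since $\ell$ is free in $\EE$, some small deformation of $\ell$ passes through the point of intersection. Thus every small deformation of $f$ is part of a deformation of $h$, and so the deformations of $h$ dominate $\YY$. Hence a very general $f'$ is free, by Lemma \ref{L:standard}(2). The function $q$ varies along $f'$, and $\EE\cdot f'=\EE\cdot f-1$. This contradicts minimality.
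\end{proof}

\subsection{Proof of Theorem \ref{T:RC}}
We argue by induction on $n=\dim V\geq1$, assuming the theorem in all smaller positive dimensions. By Lemma \ref{L:criterion}, it suffices to show that a given non-constant rational function $q$ varies along a free rational curve in $\VV$.

\emph{Step 1: the minimal model program.}
Let $\pi:Y_0\to V$ be a projective log resolution of $(V,\Delta)$, with exceptional divisors $E_1,\ldots,E_r$. Enlarge $\Sigma$ so that $\pi$ is an isomorphism over $V\setminus\Sigma$. On each birational model we keep the names $\Delta$ and $E_i$ for the strict transforms. Since $(V,\Delta)$ is klt,
\[
K_{Y_0}+\Delta+\sum E_i=\pi^*(K_V+\Delta)+\sum a_iE_i,\qquad a_i>0.
\]
For small rational $\epsilon>0$, the pair $(Y_0,\Delta+\sum(1-\epsilon a_i)E_i)$ is klt. By \cite{BCHM10}, it has a terminating minimal model program over $V$,
\[
Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_t.
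\]
Over $V$, the log canonical divisor of this pair is $\Q$-linearly equivalent to $(1-\epsilon)\sum a_iE_i$. So the same sequence is a minimal model program for the dlt pair $(Y_0,\Delta+\sum E_i)$. Therefore each $Y_j$ is $\Q$-factorial, and $\Delta+\sum E_i$ is a dlt boundary on it, where we omit the divisors already contracted.

By the negativity lemma every $E_i$ is eventually contracted, so $Y_t\to V$ is an isomorphism in codimension one. We number the $E_i$ in the order in which they are contracted.

\emph{Step 2: choosing multiplicities.}
We define positive integers $k_r,k_{r-1},\ldots,k_1$, in this order. Let $\phi:Y\to Y'$ be the step that contracts $E_i$, and put
\[
B=\Delta+\sum_{j>i}(1-\tfrac1{k_j})E_j.
\]
We have only decreased the coefficients of a dlt boundary on a $\Q$-factorial variety. Hence $(Y,E_i+B)$ is plt, and similarly $(Y',\phi_*B)$ is klt. It follows that
\[
K_Y+E_i+B=\phi^*(K_{Y'}+\phi_*B)+aE_i\qquad\text{with }a>0.
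\]
The divisor $-E_i$ is $\phi$-ample, since $\phi$ is an extremal divisorial contraction. So $\phi$ is a plt contraction, and we let $k_i$ be the integer $d$ given by Lemma \ref{L:line}.

Give each $Y_j$ the orbifold divisor $\Delta+\sum(1-1/k_i)E_i$. Say that $Y_j$ is \emph{good} if $q$ varies along a free rational curve in the root stack of this pair, taken over the complement of some small subset. By Lemma \ref{L:standard}(1), the choice of small subset does not matter.

\emph{Step 3: $Y_0$ is good.}
Take a curve $f$ from Proposition \ref{P:close} with $f(\infty)$ very general, and lift it to $Y_0$. Precompose it with $\beta\mapsto\beta^K$, where $K$ is the product of all the $m_i$ and all the $k_i$.

Away from $\beta=0$ the new curve misses the $E_i$, and it meets each $D_i$ with multiplicities divisible by $m_i$. At $\beta=0$, all its intersection multiplicities are divisible by $K$. So it lifts to the root stack over the whole of $Y_0$, which is smooth because the boundary has simple normal crossings. The lift is free by Lemma \ref{L:standard}(2), and $q$ varies along it.

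\emph{Step 4: conclusion.}
A flip is an isomorphism outside small subsets, so it preserves goodness. A divisorial contraction preserves goodness by Lemma \ref{L:push} and the choice of $k_i$. Hence $Y_t$ is good. Since $Y_t\to V$ is an isomorphism outside small subsets, $q$ varies along a free rational curve in $\VV$. \qed

\section{Minimal log discrepancies}\label{S:mld}

\subsection{Smooth surface germs in klt singularities}

\begin{proof}[Proof of Theorem \ref{T:germ}]
We may assume that $X$ is affine. By \cite[Lemma 1]{Xu14}, there is a plt contraction $\phi:Y\to X$ with $B=0$ and $\phi^{-1}(x)=E$; the divisor $E$ is called a Koll\'ar component. Take $\YY$, $\EE$ and $\ell$ from Lemma \ref{L:line}. The closure of $\phi^{-1}(\Sigma)\setminus E$ meets $E$ in a small subset of $E$. We deform $\ell$ inside $\EE$ so as to avoid this subset. Then, near $\ell$, the preimage of $\Sigma$ in $\YY$ is exactly $\EE$.

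Let $S$ be the blow-up of $\C^2$ at the origin, which is the total space of $\OO_{\P^1}(-1)$. Let $\widehat S$ be its formal completion along the zero section $\P^1$. We extend $\ell$ to a map $\widehat S\to\YY$.

The sequence
\[
0\to\ell^*T_\EE\to\ell^*T_\YY\to\OO(-1)\to0
\]
splits, because $\ell^*T_\EE$ is nef. A splitting extends $\ell$ to the first infinitesimal neighbourhood of $\P^1$, in such a way that the induced map of normal bundles is an isomorphism. The obstructions to the further extensions lie in the groups $H^1(\P^1,\ell^*T_\YY\otimes\OO(j))$ for $j\geq2$, and these vanish. We obtain a map $\widehat S\to\YY$ under which the ideal of $\EE$ pulls back to the ideal of $\P^1$.

Since $H^0(\widehat S,\OO)=\C[\![s,z]\!]$, composing with the map to $X$ gives a formal germ $\widehat F:\mathrm{Spec}\,\C[\![s,z]\!]\to X$ centred at $x$. The ideal $I$ of $\Sigma$ pulls back on $\widehat S$ to an ideal containing a power of the ideal of $\P^1$. Hence $\widehat F^*I$ does not vanish on any curve, so it contains $(s,z)^N$ for some $N$.

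By Artin approximation \cite{Art68}, there is a convergent germ $F$ with values in $X$ which agrees with $\widehat F$ modulo $(s,z)^{N+1}$. By Nakayama's lemma, $F^*I$ also contains $(s,z)^N$.
\end{proof}

\subsection{A finite-dimensional space of discs}
We now compare two dimension estimates. The idea of reading log discrepancies as codimensions of families of arcs is due to Ein--Musta\c{t}\u{a}--Yasuda \cite{EMY03}. Our finite-dimensional model is in the spirit of Grinberg--Kazhdan \cite{GK00}.

Let $X$ be an affine variety of dimension $n\geq2$ with canonical singularities, and let $x\in X$ be a closed point. Let $\pi:Y\to X$ be a log resolution of $X$ and of the ideal of $x$. Write
\[
K_Y=\pi^*K_X+\sum(a_i-1)E_i,\qquad a_i\geq1.
\]
Let $\Sigma$ be the small subset over which $\pi$ is not an isomorphism; it contains $x$ and $\Sing X$. Take $F(s,z)$ from Theorem \ref{T:germ}, and put $\gamma(s)=F(s,0)$.

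Choose a morphism $\psi:X\to\C^n$ which is \'etale at a general point of $\gamma$. Let $R$ be its ramification divisor. It is linearly equivalent to $K_X$, so after shrinking $X$ some multiple $rR$ is the divisor of a regular function $h$. After rescaling $s$, we may assume that $F(s,z)$ is defined for $s$ near $\overline\D$ and for small $z$, and that $h\circ\gamma$ has no zeros on the unit circle. Put
\[
\rho=\tfrac1r\,\#\{\text{zeros of }h\circ\gamma\text{ in }\D\},
\]
counting with multiplicity. By Rouch\'e's theorem, $\deg u^*R=\rho$ for every holomorphic disc $u$ uniformly close to $\gamma$.

Fix an integer $N>\rho+n$. Let $P$ be the vector space of pairs $p=(z,v)$, where $z\in\C$ and $v$ is an $n$-tuple of polynomials in $s$ of degree less than $N$. The map $\psi$ is \'etale along $\gamma(\partial\D)$. So for $p$ near $0$ there is a unique holomorphic map $u_p$ to $X$, defined on a fixed annulus around $\partial\D$ and close to $\gamma$, such that
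\begin{equation}\label{E:lift}
\psi(u_p(s))=\psi(F(s,z))+v(s).
\end{equation}
Define
\[
\AAA=\{p: u_p\text{ extends holomorphically over }\D\},\qquad
\BB=\{p\in\AAA:u_p(0)=x\}.
\]
The set $\AAA$ is cut out by the negative Fourier coefficients of the coordinates of $u_p$, so it is an analytic subset of a neighbourhood of $0\in P$. For $p\in\AAA$ the extension takes values in $X$, it is uniformly close to $\gamma$, and it depends holomorphically on $p$ by Cauchy's formula. Note that $u_{(z,0)}=F(\cdot,z)$, and that $0\in\BB$.

\begin{lm}\label{L:lower}
At $0$, we have $\codim_P\AAA\leq\rho$ and $\codim_P\BB\leq\rho+n$.
\end{lm}

\begin{proof}
Let $p=(z,0)$ with $z\neq0$ small. The disc $u=u_p$ avoids $\Sigma$, so it lies in the smooth locus. There is a holomorphic map $\Psi(s,\xi)$, defined for $s$ near $\overline\D$ and $\xi$ near $0\in\C^n$, such that $\Psi(s,\cdot)$ is a chart of $X$ centred at $u(s)$. To construct it, trivialise $u^*T_X$, express the frame in terms of global vector fields on the affine variety $X$, and take flows.

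For $\xi\in\WW_+^n$ near $0$ and $p'=(z',v')$ near $p$, consider the equation
\[
\psi\big(\Psi(s,\xi(s))\big)=\psi(F(s,z'))+v'(s)\qquad\text{in }\WW_+^n.
\]
Its derivative in $\xi$ at $(0,p)$ is multiplication by a holomorphic matrix, whose determinant has divisor $u^*R$. This operator is injective, with cokernel of dimension $\rho$. By the implicit function theorem, the parameters $p'$ for which there is a small solution form the common zero set of $\rho$ holomorphic functions. All of these parameters lie in $\AAA$, by the uniqueness in \eqref{E:lift}. So $\AAA$ has codimension at most $\rho$ at $p$.

The local dimension of an analytic set is upper semicontinuous. Letting $z\to0$ therefore gives the first claim. For the second, $x$ is set-theoretically cut out near $x$ by $n$ functions, namely a system of parameters. So near $0$ the set $\BB$ is cut out in $\AAA$ by $n$ equations.
\end{proof}

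\begin{lm}\label{L:upper}
Every irreducible component $\BB_0$ of $\BB$ near $0$ satisfies
\[
\codim_P\BB_0\geq\min\{N,\ \rho+\mld_x(X)\}.
\]
\end{lm}

\begin{proof}
The discs $u_p$ send an annulus around $\partial\D$ into $X\setminus\Sigma$. So they lift to discs $\tilde u_p$ in $Y$, and the lifts define a meromorphic map $\BB_0^{\mathrm{reg}}\times\D\dashrightarrow Y$. Its indeterminacy locus has codimension at least two and is proper over $\BB_0^{\mathrm{reg}}$. Thus the lifts form a holomorphic family near a general point $p\in\BB_0$.

Since $u_p(0)=x$, the point $\tilde u_p(0)$ lies on some $E_i$ with centre $x$. As $p$ is general, we may assume that the order of contact $m\geq1$ with $E_i$ at $s=0$ is constant on a neighbourhood of $p$ in $\BB_0$. Let $t$ be a local equation for $E_i$. A tangent vector $(\dot z,\dot v)\in T_p\BB_0$ then gives a section $\dot u$ of $\tilde u_p^*T_Y$ such that $dt(\dot u)$ vanishes to order at least $m$ at $s=0$. This condition defines a subsheaf of $\tilde u_p^*T_Y$ of colength $m$.

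Let $\mathcal L\subset\OO_\D^n$ be the image of that subsheaf under $d(\psi\circ\pi)$. The ramification divisor of $\psi\circ\pi$ is $\pi^*R+\sum(a_j-1)E_j$, and all $a_j\geq1$. So the colength $\lambda$ of $\mathcal L$ satisfies
\[
\lambda=m+\rho+\sum_j(a_j-1)\deg\tilde u_p^*E_j\ \geq\ \rho+ma_i\ \geq\ \rho+\mld_x(X).
\]

Differentiating \eqref{E:lift} shows that $T_p\BB_0$ lies in the kernel of the linear map
\[
P\to H^0(\OO_\D^n/\mathcal L),\qquad(\dot z,\dot v)\mapsto\dot z\,\partial_z(\psi\circ F)+\dot v.
\]
The target is a $\C[s]$-module of dimension $\lambda$, generated by the constant vectors. The images of the tuples of degree less than $j$ therefore increase strictly with $j$ until they fill the target. Hence the map has rank at least $\min\{N,\lambda\}$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{T:mld}}
The case $\dim X=1$ is clear, so let $n=\dim X\geq2$.

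Suppose first that $X$ is canonical and $\Delta=0$. We may assume that $X$ is affine. Lemmas \ref{L:lower} and \ref{L:upper} give
\[
\min\{N,\ \rho+\mld_x(X)\}\leq\rho+n.
\]
Since $N>\rho+n$, we conclude that $\mld_x(X)\leq n$.

In general, take a $\Q$-factorial dlt modification of $(X,\Delta)$ \cite[Theorem 10.4]{Fuj11}. Its underlying variety is klt, and we take a $\Q$-factorial terminalisation of that variety \cite[Corollary 1.4.3]{BCHM10}. This gives a projective birational morphism $X'\to X$ with $X'$ terminal and $\Q$-factorial, such that $K_X+\Delta$ pulls back to $K_{X'}+\Delta'$ with $\Delta'\geq0$.

Choose a closed point $x'$ over $x$. Every divisor $E$ with centre $x'$ has centre $x$ on $X$, and
\[
a(E;X,\Delta)=a(E;X',\Delta')\leq a(E;X',0).
\]
Therefore $\mld_x(X,\Delta)\leq\mld_{x'}(X')\leq n$. \qed

\section{Example: plane curves everywhere tangent to a quintic}

Let $D=\{G=0\}\subset\P^2$ be a smooth curve of degree $b$, and put $\Delta=\frac12D$. The divisor $-(K_{\P^2}+\Delta)$ has degree $3-\frac b2$, so the pair is a Fano orbifold exactly when $b\leq5$.

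For $b=5$, Theorem \ref{T:RC} says the following. Given two general points of $\P^2$, there are binary forms $x_0,x_1,x_2$ of a common degree, without common zeros, such that $[x_0:x_1:x_2]$ passes through both points and
\[
G(x_0,x_1,x_2)\ \text{ is the square of a binary form.}
\]
For $b=6$ the orbifold has numerically trivial canonical class. It therefore contains no non-constant free rational curve, and the conclusion fails.

Similarly, the klt hypothesis in Theorem \ref{T:germ} cannot be weakened to log canonical. Let $X$ be the cone over a smooth plane cubic, with vertex $x$, and let $\Sigma=\{x\}$. A germ $F$ with $F^{-1}(x)=\{0\}$ would induce a rational map from a smooth surface germ to the cubic. Such a map is regular, because the cubic contains no rational curves. Then $F$ would be a scalar function times a nowhere vanishing vector, so $F^{-1}(x)$ would contain a curve, a contradiction.

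\begin{thebibliography}{BCHM10}

\bibitem[Amb99]{Amb99} F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. \textbf{6} (1999), 573--580.

\bibitem[Art68]{Art68} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[Cam92]{Cam92} F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{25} (1992), 539--545.

\bibitem[Cam11]{Cam11} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011), 809--934.

\bibitem[CGG24]{CGG24} B.~Claudon, P.~Graf, and H.~Guenancia, \emph{Equality in the Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. \textbf{362} (2024).

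\bibitem[EM04]{EM04} L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.

\bibitem[EMY03]{EMY03} L.~Ein, M.~Musta\c{t}\u{a}, and T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem[Fuj11]{Fuj11} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem[GK00]{GK00} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. \textbf{10} (2000), 543--555.

\bibitem[HM07]{HM07} C.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), 119--136.

\bibitem[JLR25]{JLR25} E.~Jovanovic, B.~Lehmann, and E.~Riedl, \emph{Free curves and fundamental groups}, arXiv preprint (2025).

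\bibitem[KM99]{KM99} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no.~669.

\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{Kol04} J.~Koll\'ar, \emph{Seifert $G_m$-bundles}, arXiv:math/0404386 (2004).

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[LZ25]{LZ25} C.~Li and Z.~Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv preprint (2025).

\bibitem[McL16]{McL16} M.~McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. \textbf{204} (2016), 505--594.

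\bibitem[Mor79]{Mor79} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem[Ols06]{Ols06} M.~Olsson, \emph{Hom-stacks and restriction of scalars}, Duke Math. J. \textbf{134} (2006), 139--164.

\bibitem[R\v{Z}25]{RZ25} A.~F.~Ritter and F.~\v{Z}ivanovi\'c, \emph{Quantum cohomology and Floer invariants of semiprojective toric manifolds}, arXiv:2501.09011 (2025).

\bibitem[Sho88]{Sho88} V.~V.~Shokurov, \emph{Problems about Fano varieties}, Birational geometry of algebraic varieties: open problems (Katata, 1988), 30--32.

\bibitem[Wat81]{Wat81} K.-i.~Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. \textbf{83} (1981), 203--211.

\bibitem[Xu14]{Xu14} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. \textbf{150} (2014), 409--414.

\bibitem[Zha06]{Zha06} Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.

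\end{thebibliography}

\end{document}
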